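\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\alpha}
\newcommand{\B}{\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}

\title{Continued Fractions and Maharam Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ergodic invariant Radon measures of the cylinder map
$$
T(x,t)=\big(x+\A,\ t+\mathbf 1_{[0,\B)}(x)-\B\big),\qquad (x,t)\in\R/\Z\times\R,
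$$
for every irrational $\A$ and every $0<\B<1$.

Let $a_n$ and $q_n$ be the partial quotients and the denominators of $\A$. We prove that all these measures are Maharam measures if and only if
$$
\sum_n\left(\frac{\|kq_n\B\|}{\|q_n\B\|+1/a_{n+1}}\right)^{2}=\infty\quad\text{for every integer } k\geq1,
$$
and we list the measures that occur when this condition fails. The main step is to find all eigenvalues of the rotation with respect to its conformal measures. As an application we obtain the Krieger type of every piecewise linear circle homeomorphism with two break points and irrational rotation number.

The classification problem goes back to Aaronson, Nakada, Sarig and Solomyak \cite{anss}.
\end{abstract}

\maketitle

\section{Notation and Results}

Let $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$, and let $\|x\|$ be the distance from $x$ to $\Z$. Fix an irrational $\A\in(0,1)$ and a number $\B\in(0,1)$. Put
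$$
Rx=x+\A,\qquad \varphi=\mathbf 1_{[0,\B)}-\B,\qquad T(x,t)=(Rx,\ t+\varphi(x)).
$$
Define $S_N$, $N\in\Z$, by $T^N(x,t)=(R^Nx,\,t+S_N(x))$. For $N\ge1$, $S_N(x)$ is the number of visits of $x,Rx,\dots,R^{N-1}x$ to $[0,\B)$, minus $N\B$.

Let $\A=[0;a_1,a_2,\dots]$ have convergents $p_n/q_n$. Put $\eta_n=q_n\A-p_n$ and $\theta_n=|\eta_n|$. The $\eta_n$ alternate in sign, and (see \cite{khinchin})
$$
\theta_{n-1}=a_{n+1}\theta_n+\theta_{n+1},\qquad \theta_n<\frac1{q_{n+1}},\qquad \|i\A\|\geq\theta_{n-1}\ \text{ for } 0<i<q_n.
$$
Also $\theta_{n+2}<\theta_n/2$ and $q_{n+2}\geq2q_n$.

We use the following known fact \cite{anss,conze-guivarch}. For every $\lambda\in\R$ there is exactly one Borel probability measure $\mu_\lambda$ on $\T$ such that
\begin{equation}\label{eq:conf}
\mu_\lambda(RA)=\int_Ae^{\lambda\varphi}\,d\mu_\lambda\quad\text{for all Borel sets } A.
\end{equation}
By uniqueness, this \emph{conformal measure} is ergodic for $R$, and $\mu_0$ is Lebesgue measure.

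\begin{definition}
An \emph{ergodic measure} is a nonzero $T$-invariant Borel measure on $\T\times\R$ that is finite on compact sets and for which every invariant Borel set is null or conull. The \emph{Maharam measures} are the positive multiples of the $T$-invariant measures
$$
d\nu_\lambda=e^{-\lambda t}\,d\mu_\lambda(x)\,dt,\qquad\lambda\in\R.
$$
\end{definition}

Our results are expressed through one series. Put
\begin{equation}\label{eq:series}
\eps_n=\|q_n\B\|,\qquad L_n=\frac1{\eps_n+1/a_{n+1}},\qquad
\Sigma(\gamma)=\sum_{n\geq1}L_n^2\,\|q_n\gamma\|^2 .
\end{equation}
Note that $L_n\geq2/3$. Let $\kappa$ be the least integer $k\geq1$ with $\Sigma(k\B)<\infty$, and let $\kappa=\infty$ if there is none.

\begin{theorem}\label{thm:main}
For every irrational $\A$ and every $\B\in(0,1)$ the conditions below are equivalent.
\begin{itemize}
\item[\bf (C1)] Every ergodic measure is a Maharam measure.
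\item[\bf (C2)] $\nu_\lambda$ is ergodic for at least one $\lambda\neq0$.
\item[\bf (C3)] $\kappa=\infty$.
\end{itemize}
When they hold, $\nu_\lambda$ is ergodic for all $\lambda\in\R$.
\end{theorem}

\begin{remark}\label{rem:cob}
Suppose that $\B\in\Z\A+\Z$. Then $\varphi(x)=\{x-\B\}-\{x\}$ equals $\psi\circ R-\psi$ for a bounded $\psi$. The ergodic measures are the multiples of Lebesgue measure lifted to the graphs $t=\psi(x)+s$. Here $\kappa=1$, and all three conditions fail.
\end{remark}

The next estimate is useful for examples. Let $M\subset\N$ and $\omega=\sum_{m\in M}\eta_m$. Since $q_n\eta_m\equiv q_m\eta_n\pmod1$, the number $a_{n+1}\|q_n\eta_m\|$ is at most $q_{n+1}/q_{m+1}$ for $n<m$, and at most $q_m/q_n$ for $n>m$. Hence
\begin{equation}\label{eq:omega}
\big\|q_n\omega-\mathbf 1_M(n)\,q_n\eta_n\big\|\leq\frac1{a_{n+1}}\sum_{m\in M}\frac{2^{1-|m-n|/2}}{a_{m+1}}.
\end{equation}

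\noindent{\bf Examples.}
\begin{enumerate}
\item If $\B$ is rational, then $\kappa$ is its denominator.
\item Let all $a_n$ be even, let $a_n\to\infty$, and let $\B=\frac12+\eta_2+\eta_4+\cdots$. By \eqref{eq:omega}, modulo $1$,
$$
q_n\B\equiv\frac12+\frac{1+o(1)}{a_{n+1}}\quad(n\text{ even}),\qquad q_n\B\equiv\frac{o(1)}{a_{n+1}}\quad(n\text{ odd}),
$$
and the terms $o(1)$ are square summable if $\sum a_n^{-2}<\infty$. So $\B\notin\Q\A+\Q$, and
$$
\kappa=2\ \text{ if }\ \sum a_n^{-2}<\infty,\qquad \kappa=\infty\ \text{ otherwise}.
$$
The first case occurs for $\A=\tanh\frac12=[0;2,6,10,\dots]$, and the second for $a_n=2\lceil\sqrt n\,\rceil$.
\end{enumerate}

\begin{corollary}\label{cor:bad}
Condition {\bf (C1)} holds for all $\B\notin\Q\A+\Q$ if and only if the $a_n$ are bounded. If they are unbounded, then for every $k\geq2$ there are continuum many $\B$ with $\kappa=k$.
\end{corollary}

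Indeed, if the $a_n$ are bounded, then $\Sigma(k\B)<\infty$ forces $k\B\in\Z\A+\Z$, by Lemma~\ref{lem:orbit} below. If they are unbounded, choose an infinite set $M$ with no two consecutive elements and with $\sum_{m\in M}1/a_{m+1}<\infty$. We may assume that either $k\nmid q_m$ for all $m\in M$, or $k\nmid p_m$ for all $m\in M$. Put $\B_0=1/k$ or $\B_0=\A/k$ accordingly. The numbers $\B\equiv\B_0+\sum_{m\in M'}\eta_m$, $M'\subset M$, take continuum many values. By \eqref{eq:omega}, $\|q_n(\B-\B_0)\|\to0$. So $L_n$ is bounded on $M$, and \eqref{eq:omega} gives $\Sigma(k\B)<\infty$. Conversely, $\Sigma(j\B)<\infty$ implies $\|jq_n\B_0\|\to0$, and then $k\mid j$.

\smallskip
Two further theorems explain the series and cover the case $\kappa<\infty$. Call $\gamma\in\R$ an \emph{eigenvalue} of $\mu_\lambda$ if $g\circ R=e(\gamma)g$ for some nonzero $g\in L^\infty(\mu_\lambda)$. By ergodicity $|g|$ is constant, so the eigenvalues form a group. It contains $\Z\A+\Z$, with equality for $\lambda=0$.

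\begin{theorem}\label{thm:eig}
Let $\lambda\neq0$. Then $\gamma$ is an eigenvalue of $\mu_\lambda$ if and only if $\Sigma(\gamma)<\infty$.
\end{theorem}

Put $\kappa_\lambda=\kappa$ for $\lambda\ne0$. Let $\kappa_0$ be the least $k\geq1$ with $k\B\in\Z\A+\Z$, or $\infty$ if there is none. Thus $\kappa_\lambda$ is always the order of $\B$ modulo the eigenvalues of $\mu_\lambda$. When it is finite, write an eigenfunction for $\kappa_\lambda\B$ as $e(-\kappa_\lambda\psi_\lambda)$, with $\psi_\lambda$ Borel. Then
\begin{equation}\label{eq:psi}
\psi_\lambda(Rx)\equiv\psi_\lambda(x)+\varphi(x)\pmod{1/\kappa_\lambda}\quad\text{for $\mu_\lambda$-a.e. } x.
\end{equation}
So the following measures are $T$-invariant:
$$
\nu_{\lambda,s}=\int_\T\ \sum_{t\,\in\,\psi_\lambda(x)+s+\Z/\kappa_\lambda}e^{-\lambda t}\,\delta_{(x,t)}\ d\mu_\lambda(x),\qquad 0\leq s<1/\kappa_\lambda .
$$

\begin{theorem}\label{thm:list}
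Let $\B\notin\Z\A+\Z$. Up to positive factors, the ergodic measures are exactly the $\nu_\lambda$ with $\kappa_\lambda=\infty$ and the $\nu_{\lambda,s}$ with $\kappa_\lambda<\infty$.
\end{theorem}

Theorem \ref{thm:main} follows from Theorem \ref{thm:list} and Remark \ref{rem:cob}, because $\kappa\leq\kappa_0$.

We prove Theorem \ref{thm:eig} in Section 2 and Theorem \ref{thm:list} in Section 3. Section 4 describes earlier work and gives the application to circle homeomorphisms.

\section{Proof of Theorem \ref{thm:eig}.}

We begin with a lemma that is used in both proofs. From now on the indices $n$ are at least $5$. Write $u_n=S_{q_n}$.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{itemize}
\item[\rm(A)] $|u_n|\leq2$ and $u_n\equiv-q_n\B\pmod 1$. In particular $|u_n|\geq\eps_n$.
\item[\rm(B)] Let $0\leq N\leq q_n$. The restriction of $S_N$ to a closed arc of length $\theta_{n-1}$ is a step function with at most two jumps. They have size $1$, and if there are two, they have opposite signs.
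\item[\rm(C)] $\displaystyle\int_0^{\eta_{n-1}}u_n(x+s)\,ds=\int_0^{\eta_n}u_{n-1}(x+s)\,ds$ for all $x$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound in (A) is the Denjoy--Koksma inequality \cite{herman}: a sum of $q_n$ consecutive values of a function of mean zero is bounded by its variation. The congruence is clear.

The function $S_N$ is right continuous. It jumps up by $1$ at the points $-i\A$ and down by $1$ at the points $\B-i\A$, $0\le i<N$. Each of these two sets is $\theta_{n-1}$-separated, which gives (B).

Let $\Phi$ be a periodic primitive of $\varphi$, and let $\Phi_N=\sum_{0\le i<N}\Phi\circ R^i$. Both sides of (C) equal $(\Phi_{q_n+q_{n-1}}-\Phi_{q_n}-\Phi_{q_{n-1}})(x)$.
\end{proof}

For the rest of this section fix $\lambda\neq0$, and regard $(\T,\mu)$, $\mu=\mu_\lambda$, as a probability space. The constants $c>0$, and those implied by $\ll$, $\gg$ and $\asymp$, depend only on $\lambda$. By \eqref{eq:conf} and Lemma \ref{lem:basic}(A),
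\begin{equation}\label{eq:dist}
\mu(A+\eta_n)\asymp\mu(A)\quad\text{for all $n$ and all Borel sets } A.
\end{equation}
In particular $\mu$ has no atoms.

Let $I_n$ be the arc between $0$ and $\eta_n$, closed on the left and open on the right. Put $B_n=I_{n-1}\cup I_n$, and let $h_n=q_n$ on $I_{n-1}$ and $h_n=q_{n-1}$ on $I_n$. Recall the two towers of the rotation: every $x\in\T$ can be written uniquely as
$$
x=R^{N_n}Y_n,\qquad Y_n\in B_n,\quad 0\leq N_n<h_n(Y_n).
$$
Each column of level $n+1$ is a concatenation of columns of level $n$. More precisely, $D_n=N_{n+1}-N_n$ vanishes if $Y_{n+1}\in I_{n+1}$, and if $Y_{n+1}\in I_n$ its possible values are
\begin{equation}\label{eq:digits}
0\qquad\text{and}\qquad q_{n-1}+lq_n,\quad 0\leq l<a_{n+1}.
\end{equation}

Cut $B_n$ at $0$ and at $Y_n(\B)$ into at most three half-open arcs, the \emph{cells} of level $n$. Let $Z_n$ be the cell containing $Y_n$, and let $\PP_n$ be the partition of $\T$ into arcs according to the value of $(N_n,Z_n)$. Then $\varphi$ is constant on the arcs of $\PP_n$. These partitions refine one another and their mesh tends to $0$. For $m\geq n$, both $Y_m$ and $N_m-N_n$ are functions of $Y_n$.

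By \eqref{eq:conf}, given $Y_m=y$, the point $x$ equals $R^iy$ with probability
\begin{equation}\label{eq:cond}
\frac{e^{\lambda S_i(y)}}{W_m(y)},\qquad 0\leq i<h_m(y),\qquad\text{where }\ W_m(y)=\sum_{0\le i<h_m(y)}e^{\lambda S_i(y)}.
\end{equation}
These probabilities depend only on the cell of $y$. So $\E(F\mid Y_m)$ is a function of $Z_m$ whenever $F$ is $\PP_m$-measurable. Summing \eqref{eq:cond} over a column of level $n\leq m$ gives
\begin{equation}\label{eq:cond2}
\Prob(Y_n=R^iy\mid Y_m=y)=\frac{e^{\lambda S_i(y)}\,W_n(R^iy)}{W_m(y)}\qquad(R^iy\in B_n,\ \ 0\le i<h_m(y)).
\end{equation}
By Lemma \ref{lem:basic}(B),
\begin{equation}\label{eq:W}
W_n(y')\ll W_n(y'')\quad\text{for } y'\in B_n,\ y''\in I_{n-1}.
\end{equation}

\begin{lemma}\label{lem:arc}
For every $n$ there is an arc $A_n\subset I_{n-1}$ such that the points within $\theta_{n+10}$ of a point of $A_n$ all lie in one cell of level $n$, and
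$$
\Prob(Y_n\in A_n\mid Y_m=y)\gg1\quad\text{for all } m\geq n+12,\ y\in B_m.
$$
\end{lemma}

\begin{proof}
Put $\theta=\theta_{n+10}$, so that $\theta<\theta_{n-1}/32$. The cells in $I_{n-1}$ have at most three endpoints in all. Let $G$ be the set of points of $I_{n-1}$ at distance more than $2\theta$ from these endpoints. If $x\in I_{n-1}$, then for one choice of sign the four points $x\pm5l\theta$, $0\leq l\leq3$, lie in $I_{n-1}$, and at least one of them lies in $G$. So $\mu(I_{n-1})\ll\mu(G)$, by \eqref{eq:dist}.

The set $G$ consists of at most two arcs. Let $G'$ be one of largest measure, and put $A_n=G'+[-\theta,\theta]$. This arc has the first property. The arc $B^+=B_n+[-\theta,\theta]$ is covered by the translates $I_{n-1}+l\eta_{n-1}$, $|l|\leq2$. Hence $\mu(B^+)\ll\mu(G')$.

Now write $h_m(y)=q_j$. Then $\theta_{j-1}\leq\theta$. Let $U=y+[-\theta_{j-1},\theta_{j-1}]$. The arcs $R^iU$, $0\le i<q_j$, cover $\T$ with multiplicity at most $3$, and $\mu(R^iU)\asymp e^{\lambda S_i(y)}\mu(U)$ by Lemma~\ref{lem:basic}(B). Therefore
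$$
\mu(U)\sum_{R^iy\in B_n}e^{\lambda S_i(y)}\ll\mu(B^+)\ll\mu(G')\ll\mu(U)\sum_{R^iy\in A_n}e^{\lambda S_i(y)}.
$$
Since $\mu(U)>0$, the lemma follows from \eqref{eq:cond2} and \eqref{eq:W}.
\end{proof}

By Lemma \ref{lem:arc}, conditioning a real function of $Z_n$ on $Y_{n+12}$ multiplies its oscillation by at most $1-c$. The result is a function of $Z_{n+12}$, so we can repeat. Thus, for every union $A$ of arcs of $\PP_n$,
\begin{equation}\label{eq:mix}
|\Prob(A\mid Y_m)-\mu(A)|\leq(1-c)^{\lfloor(m-n)/12\rfloor},\qquad m\geq n.
\end{equation}

The next lemma shows that $L_n$ is the spread of the digit $l$ in \eqref{eq:digits}.

\begin{lemma}\label{lem:runs}
Let $y\in I_n$ and $a=a_{n+1}$. For $0\leq l<a$ put
$$
\pi_l=\Prob(D_n=q_{n-1}+lq_n\mid Y_{n+1}=y),
$$
and let $d$ be the distance on the cycle $\Z/a\Z$.
\begin{itemize}
\item[\rm(A)] For some $l^*$ we have $\sum_l\pi_l\,d(l,l^*)^2\ll L_n^2$.
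\item[\rm(B)] If $L_n\geq16$, there is an interval of at least $a/2$ indices $l$, of total probability $\gg1$, on which $Z_n$ is constant and $\pi_l$ is a geometric progression of ratio $e^{\pm\lambda\eps_n}$.
\end{itemize}
\end{lemma}

\begin{proof}
The corresponding values $y_l=y+\eta_{n-1}+l\eta_n$ of $Y_n$ move monotonically through $I_{n-1}$. Sorting them by cells splits the indices into at most two intervals, which we call \emph{runs}. On a run $u_n(y_l)$ has a constant value $u$, its \emph{slope}, and $\pi_{l+1}=e^{\lambda u}\pi_l$ by \eqref{eq:cond2}. If there are two runs, their slopes differ by exactly $1$, since $\B$ is then interior to exactly one floor of the tower over $I_{n-1}$. Moreover
\begin{equation}\label{eq:balance}
\Big|\sum_{l<a}u_n(y_l)\Big|=|u_{n+1}(y)-u_{n-1}(y)|\leq4.
\end{equation}
By \eqref{eq:cond2}, \eqref{eq:W} and \eqref{eq:balance}, we have $\pi_l\asymp\pi_{l'}$ whenever $d(l,l')=1$, including the pair $0,\,a-1$. Also $\Prob(D_n=0\mid Y_{n+1}=y)\ll\pi_0$.

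(A) If $a\eps_n\leq4$, then $a\leq5L_n$ and any $l^*$ will do. Otherwise \eqref{eq:balance} shows that there are two runs, with slopes of opposite signs. So the ends at which the two progressions are largest are neighbours on the cycle. Let $l^*$ be one of them. Away from these ends both progressions decay with ratio at most $e^{-|\lambda|\eps_n}$. Hence the sum is $\ll\eps_n^{-2}\ll L_n^2$.

(B) Here $\eps_n\leq1/16$ and $a\geq16$. Take a run of length at least $a/2$. If its slope were not $\pm\eps_n$, it would have modulus at least $15/16$. The left side of \eqref{eq:balance} would then be at least $\frac a2\big(\frac{15}{16}-\frac1{16}\big)\geq7$, which is false. So this slope is $\pm\eps_n$, and the slope of the other run, if there is one, has modulus at least $15/16$. The probability of the other run is therefore comparable to that of one of its ends, which is a neighbour of an end of the long run. Hence the long run has probability $\gg1$.
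\end{proof}

We also need an elementary inequality.

\begin{lemma}\label{lem:pair}
Let $(w_i)$ be a finite probability vector, let $|z_i|\leq1$, and let $0<b\le1$ and $\sigma\in\R$. Suppose that, on a set of indices of total weight at least $b$, there is an at most two-to-one map $i\mapsto i'$ with $w_{i'}\geq bw_i$ and $z_{i'}=e(\pm\sigma)z_i$. Then
$$
\Big|\sum_iw_iz_i\Big|\leq1-2b^2\|\sigma\|^2.
$$
\end{lemma}

\begin{proof}
For each $i$ in the set, split off $\frac b3w_i(z_i+z_{i'})$ from the sum. All remaining weights are nonnegative. Now use $|z_i+z_{i'}|\leq2|\cos\pi\sigma|\leq2-8\|\sigma\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eig}]
Put $\delta_n=\|q_n\gamma\|$.

\smallskip
\noindent{\bf Case 1}. $\Sigma(\gamma)<\infty$. We construct an eigenfunction.

For each $n$ fix $y\in I_n$, and take $\pi_l$ and $l^*$ from Lemma \ref{lem:runs}. By Lemma \ref{lem:basic}(B), another choice of $y$ changes $\pi_l$ by a bounded factor. So $\mu(D_n=q_{n-1}+lq_n)\ll\pi_l$. The set $\{D_n=0\}$ is the union of
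$$
\bigcup_{0\le i<q_{n-1}}R^iI_n\qquad\text{and}\qquad\bigcup_{0\le i<q_n}R^iI_{n+1}.
$$
These are carried into $\{D_n=q_{n-1}\}$ by $R^{q_{n-1}}$ and $R^{q_{n-1}+q_n}$ respectively. So $\mu(D_n=0)\ll\pi_0$, by \eqref{eq:dist}.

Let $X_n\in(-\frac12,\frac12]$ be congruent to $\gamma(D_n-l^*q_n)$ modulo $1$. Since $a_{n+1}q_n=q_{n+1}-q_{n-1}$, we have
$$
|X_n|\leq d(l,l^*)\,\delta_n+2\delta_{n-1}+\delta_{n+1},
$$
where $l$ is read as $0$ if $D_n=0$. Lemma \ref{lem:runs}(A) now gives $\sum\|X_n\|_2^2<\infty$.

Ibragimov's inequality \cite[\S20, Lemma 1]{billingsley} says the following. If two $\sigma$-algebras satisfy $|\mu(A\cap B)-\mu(A)\mu(B)|\leq\phi\,\mu(B)$ for all $A$ in the first and $B$ in the second, then $|\mathrm{Cov}(X,X')|\leq2\sqrt\phi\,\|X\|_2\|X'\|_2$ for $X$ and $X'$ measurable with respect to them. Here $X_n$ is $\PP_{n+1}$-measurable and $X_m$ is a function of $Y_m$. So \eqref{eq:mix} yields
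$$
|\mathrm{Cov}(X_n,X_m)|\ll e^{-c|m-n|}\,\|X_n\|_2\|X_m\|_2 .
$$
It follows that $\sum(X_n-\E X_n)$ converges in $L^2(\mu)$. Hence, for suitable constants $C_n$, the functions $e(\gamma N_n-C_n)$ converge almost everywhere along a subsequence to a function $g$ of modulus $1$. If $Rx\neq0$, then for large $n$ we have $Rx\notin B_n$, and so $N_n(Rx)=N_n(x)+1$. Thus $g\circ R=e(\gamma)g$.

\smallskip
\noindent{\bf Case 2}. $\Sigma(\gamma)=\infty$. For a function $f$ on the cells of level $n$, and $m\geq n$, put
$$
\KK_{n,m}f=\E\big(e(\gamma(N_m-N_n))\,f(Z_n)\ \big|\ Y_m\big).
$$
This is a function on the cells of level $m$. In the supremum norm $\|\KK_{n,m}\|\leq1$, and $\KK_{n,m}=\KK_{j,m}\KK_{n,j}$ for $n\le j\le m$. We claim that, for $n\ge15$,
\begin{equation}\label{eq:contr}
\|\KK_{n-10,\,n+13}\|\leq1-c\min(1,L_n\delta_n)^2 .
\end{equation}
We may assume that $\delta_n>0$.

First let $L_n<16$. Fix $y\in B_{n+3}$ and $f$ with $\|f\|_\infty\le1$. Write $\KK_{n-10,n+3}f(y)$ as a sum over $i$, with the weights \eqref{eq:cond2}. By Lemma \ref{lem:arc}, the indices with $R^iy\in A_{n-10}$ have total weight $\gg1$. Since $h_{n+3}(y)\geq2q_n$, for each of them one of the numbers $i'=i\pm q_n$ lies in $[0,h_{n+3}(y))$. The points $R^iy$ and $R^{i'}y$ lie in the same cell of level $n-10$, and their weights are comparable. Lemma \ref{lem:pair}, with $\sigma=q_n\gamma$, gives \eqref{eq:contr}.

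Now let $L_n\geq16$. Put $j=\min(\lfloor L_n/4\rfloor,\lfloor1/(2\delta_n)\rfloor)$. Then
$$
1\leq j\leq a_{n+1}/4,\qquad j\eps_n\leq1,\qquad \|jq_n\gamma\|=j\delta_n\gg\min(1,L_n\delta_n).
$$
Let $y\in I_n$. Each index $l$ in the interval of Lemma \ref{lem:runs}(B) has a partner $l\pm j$ in that interval, of comparable probability. By Lemma \ref{lem:pair},
$$
|\KK_{n,n+1}f|\leq\big(1-c\min(1,L_n\delta_n)^2\big)\|f\|_\infty\quad\text{on } I_n .
$$
By Lemma \ref{lem:arc}, $\Prob(Y_{n+1}\in I_n\mid Y_{n+13})\gg1$. This gives \eqref{eq:contr} again.

The series $\sum\min(1,L_n\delta_n)^2$ diverges along some residue class modulo $23$. So \eqref{eq:contr} implies that $\|\KK_{n,m}\|\to0$ as $m\to\infty$, for every $n$.

Suppose that $g$ is bounded and $g\circ R=e(\gamma)g$. Then $g=e(\gamma N_m)\,g(Y_m)$ almost everywhere. Let $F$ be $\PP_n$-measurable, and put $f=\E(e(\gamma N_n)F\mid Y_n)$. Then
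$$
\int gF\,d\mu=\E\big(g(Y_m)\,\KK_{n,m}f\big)\longrightarrow0\qquad(m\to\infty).
$$
So $g$ is orthogonal to all such $F$, for all $n$, and $g=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:list}.}

Let $\tau_s(x,t)=(x,t+s)$. These maps commute with $T$, so they take ergodic measures to ergodic measures. For an ergodic measure $\nu$ consider the group
$$
H(\nu)=\{s\in\R\mid \tau_{s*}\nu\text{ is proportional to }\nu\}.
$$
The main point is to show that it contains $1$. We use two standard lemmas and include their short proofs.

\begin{lemma}\label{lem:orbit}
If $a_{n+1}\|q_n\gamma\|\to0$, then $\gamma\in\Z\A+\Z$.
\end{lemma}

\begin{proof}
Let $r_n$ be an integer nearest to $q_n\gamma$. The integers $r_{n+1}-a_{n+1}r_n-r_{n-1}$ tend to $0$, so they vanish for large $n$. Since $p_nq_{n-1}-p_{n-1}q_n=\pm1$, there are $i,j\in\Z$ with $r_n=ip_n+jq_n$ for large $n$. Divide by $q_n$ and pass to the limit.
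\end{proof}

\begin{lemma}\label{lem:period}
Let $\nu$ be an ergodic measure, and let $k_j$ be integers with $\|k_j\A\|\to0$. Let $E_j$ be Borel subsets of a fixed compact set, with $\inf\nu(E_j)>0$. If $\sup_{(x,t)\in E_j}|S_{k_j}(x)-s|\to0$, then $s\in H(\nu)$.
\end{lemma}

\begin{proof}
Along a subsequence the measures $\nu|_{E_j}$ converge weakly to a nonzero measure $\nu'\leq\nu$. Their images under $T^{k_j}$ are bounded by $\nu$ and converge to $\tau_{s*}\nu'$. So $\tau_{s*}\nu'$ is bounded by both $\nu$ and $\tau_{s*}\nu$. Two ergodic measures that are not mutually singular are proportional, because the density of either one with respect to their sum is invariant.
\end{proof}

Suppose that $H(\nu)$ contains a number $b>0$, and define $\lambda$ by $\tau_{b*}\nu=e^{\lambda b}\nu$. Then $e^{\lambda t}\nu$ is $\tau_b$-invariant. It descends to a finite measure $\tilde\nu$ on $\T\times\R/b\Z$, which satisfies
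\begin{equation}\label{eq:tilde}
\tilde\nu(TE)=\int_Ee^{\lambda\varphi(x)}\,d\tilde\nu .
\end{equation}
By uniqueness in \eqref{eq:conf}, the projection of $\tilde\nu$ to $\T$ is a multiple of $\mu_\lambda$.

\begin{lemma}\label{lem:one}
If $\B\notin\Z\A+\Z$, then $1\in H(\nu)$ for every ergodic measure $\nu$.
\end{lemma}

\begin{proof}
Assume that $1\notin H(\nu)$, and fix a compact set $K$ with $\nu(K)>0$.

\smallskip
\noindent{\bf Case 1}. $\eps_n\to0$. By Lemma \ref{lem:orbit} there is $c_0>0$ such that $a_{n+1}\eps_n\geq c_0$ for infinitely many $n$. We consider only these $n$; along them $a_{n+1}\to\infty$.

By Lemma \ref{lem:basic}(C), the mean of $u_n$ over any arc of length $\theta_{n-1}$ has modulus at most $2/a_{n+1}$. By Lemma \ref{lem:basic}(B), it follows that $|u_n|\leq1+2/a_{n+1}$. So for large $n$ the values of $u_n$ are among $v_n$ and $v_n\pm1$, where $|v_n|=\eps_n$.

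Let $u_n(x)=v_n$. We claim that $u_n=v_n$ throughout at least one of the two closed arcs of length $\theta_{n-1}/4$ with endpoint $x$. Otherwise each of them contains a jump. Consider the arc of length $\theta_{n-1}$ centred at $x$. By Lemma \ref{lem:basic}(B), $u_n-v_n$ then has one fixed value $\pm1$ on at least half of this arc, and vanishes on the rest. For large $n$ this contradicts the bound on the mean.

Fix $0<s<c_0/4$ and put $j=\lfloor s/\eps_n\rfloor$. Then $j\theta_n\leq\theta_{n-1}/4$ and $|jv_n|\to s$. By the claim, every $x$ satisfies one of the four equations
$$
S_{q_n}(x)=v_n+1,\quad S_{q_n}(x)=v_n-1,\quad S_{jq_n}(x)=jv_n,\quad S_{-jq_n}(x)=-jv_n.
$$
One of them holds on a subset of $K$ of measure at least $\nu(K)/4$. After passing to a subsequence, Lemma \ref{lem:period} shows that $H(\nu)$ contains $1$ or $s$. So it contains the interval $(0,c_0/4)$, and therefore equals $\R$. This is a contradiction.

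\smallskip
\noindent{\bf Case 2}. $\eps_n\not\to0$. Each $u_n$ takes at most five values, all of modulus between $\eps_n$ and $2$. So Lemma \ref{lem:period} gives a number $b>0$ in $H(\nu)$. Take $\lambda$ as in \eqref{eq:tilde} and put $\mu=\mu_\lambda$. Then $\nu(A\times[0,b))$ is at least a constant times $\mu(A)$.

Let $|s_n|\leq\theta_{n-1}$, and suppose that $\mu(A+s_n)$ is at least a constant times $\mu(A)$, for all $n$ and $A$. We claim that
\begin{equation}\label{eq:rigid}
\mu\{x\mid u_n(x+s_n)\neq u_n(x)\}\longrightarrow0 .
\end{equation}
Indeed, $u_n(x+s_n)-u_n(x)\in\{0,\pm1\}$ by Lemma \ref{lem:basic}(B). If \eqref{eq:rigid} failed, then along a subsequence $u_n$ would take two values differing by $1$, each on a set of measure bounded below. By Lemma \ref{lem:period}, $H(\nu)$ would contain two numbers differing by $1$.

If $\lambda\neq0$, take $s_n=\eta_n$. By \eqref{eq:rigid}, $S_{2q_n}=2u_n$ outside a set of measure $o(1)$. Both functions are uniformly bounded, and $\int e^{\lambda S_N}d\mu=1$ for every $N$. Hence
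$$
\int(e^{\lambda u_n}-1)^2\,d\mu=\int e^{2\lambda u_n}\,d\mu-1\longrightarrow0 .
$$
This is impossible, since $|u_n|\geq\eps_n$.

If $\lambda=0$, then $\mu$ is Lebesgue measure and any $|s_n|\le\theta_{n-1}$ are allowed. So $\|u_n(\cdot+s)-u_n\|_1\to0$, uniformly for $|s|\leq\theta_{n-1}$. Lemma \ref{lem:basic}(C), used twice, gives
$$
\|u_n\|_1\leq\frac{\theta_n}{\theta_{n-1}}\|u_{n-1}\|_1+o(1)\leq\tfrac12\|u_{n-2}\|_1+o(1).
$$
Thus $\|u_n\|_1\to0$, which again contradicts $|u_n|\geq\eps_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:list}]
Let $\nu$ be an ergodic measure. By Lemma \ref{lem:one} we may take $b=1$ in \eqref{eq:tilde}. This defines $\lambda=\lambda(\nu)$ and a measure $\tilde\nu$ on $\T^2$, where $T$ acts by $(x,t)\mapsto(x+\A,t-\B)$. Rescale $\nu$ so that $\tilde\nu$ projects to $\mu_\lambda$, and let $\rho_x$ be its conditional probability measures on the fibres.

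The density in \eqref{eq:tilde} depends only on $x$. So, for almost every $x$, $\rho_{Rx}$ is the translate of $\rho_x$ by $-\B$. The Fourier coefficients $g_k(x)=\int e(-kt)\,d\rho_x(t)$ therefore satisfy
$$
g_k\circ R=e(k\B)\,g_k .
$$
If $\kappa_\lambda=\infty$, then $g_k=0$ for all $k\neq0$. So $\rho_x$ is Lebesgue measure and $\nu=\nu_\lambda$.

If $\kappa_\lambda<\infty$, then $g_k=0$ unless $\kappa_\lambda\mid k$. So $\rho_x$ is invariant under translation by $1/\kappa_\lambda$. By \eqref{eq:psi}, the residue of $t-\psi_\lambda(x)$ modulo $1/\kappa_\lambda$ is $T$-invariant $\nu$-almost everywhere, and hence equals a constant $s$. So $\rho_x$ is uniform on $\psi_\lambda(x)+s+\Z/\kappa_\lambda$, and $\nu$ is a multiple of $\nu_{\lambda,s}$.

It remains to show that all the listed measures are ergodic. For fixed $\lambda$ they are vertical translates of one another, up to factors. So it is enough to find, for each $\lambda$, one ergodic measure $\nu$ with $\lambda(\nu)=\lambda$.

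By the ergodic decomposition theorem \cite{aaronson,greschonig-schmidt}, $\nu_\lambda=\int\nu^\omega\,dP(\omega)$, where the $\nu^\omega$ are $\sigma$-finite, invariant and ergodic. Almost all of them are finite on compact sets, because $\nu_\lambda$ is. Evaluating on $\T\times[j,j+1)$, we get
$$
e^{-j\lambda}\,\nu_\lambda(\T\times[0,1))=\int e^{-j\lambda(\nu^\omega)}\,\nu^\omega(\T\times[0,1))\,dP(\omega),\qquad j=0,1,2.
$$
So $e^{-\lambda(\nu^\omega)}$ has mean $e^{-\lambda}$ and variance $0$ with respect to a probability measure equivalent to $P$. Hence $\lambda(\nu^\omega)=\lambda$ for almost every $\omega$.
\end{proof}

\section{Motivation: Cylinder flows and circle maps.}

An irrational rotation has only one invariant probability measure. The corresponding question for its extension $T$ is to find all ergodic invariant Radon measures.

Oren \cite{oren} proved that Lebesgue measure $\nu_0$ is ergodic on $\T\times\R$ if and only if $\B\notin\Q\A+\Q$. The classification of all ergodic measures was begun by Aaronson, Nakada, Sarig and Solomyak \cite{anss}. They treated rational $\B$, and irrational $\B$ under Diophantine hypotheses. Conze \cite{conze} gave further sufficient conditions for {\bf (C1)}, and showed that step cocycles over rotations can have ergodic measures of other kinds. Sarig \cite{sarig} and Raugi \cite{raugi} described the ergodic measures of general skew products, up to a closed subgroup and a measurable transfer function that depend on the measure.

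To our knowledge, neither a necessary and sufficient condition for {\bf (C1)} nor a list valid for all $(\A,\B)$ was known. The second example in Section 1 shows that {\bf (C1)} cannot be decided from the limit points of $q_n\B$ modulo $1$, nor from the ergodicity of $\nu_0$.

The measures $\mu_\lambda$ also have a geometric meaning, used by Nakada \cite{nakada} and in \cite{anss}.

\begin{example}
Let $f$ be an orientation preserving, piecewise linear homeomorphism of $\T$ with exactly two break points and rotation number $\A$. By Denjoy's theorem for such maps, $f=\chi R\chi^{-1}$ for a homeomorphism $\chi$, and $\log f'\circ\chi$ has mean zero \cite{herman}. We may assume that the break points are $\chi(0)$ and $\chi(\B)$. Then $\log f'\circ\chi=\lambda\varphi$, where $e^\lambda\neq1$ is the ratio of the two slopes. So $\chi$ carries $\mu_\lambda$ to Lebesgue measure, and $(T,\nu_\lambda)$ is the Maharam extension of $f$, with the vertical coordinate rescaled by $\lambda$.

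Theorem \ref{thm:eig} therefore gives the $L^\infty$-eigenvalues of $f$. Theorem \ref{thm:list} and Remark~\ref{rem:cob} give its Krieger type with respect to Lebesgue measure:
$$
\mathrm{II}_1\ \text{ if }\kappa=1,\qquad
\mathrm{III}_{\exp(-|\lambda|/\kappa)}\ \text{ if }2\leq\kappa<\infty,\qquad
\mathrm{III}_1\ \text{ if }\kappa=\infty .
$$
Here we use that $\kappa=1$ forces $a_{n+1}\eps_n\to0$, and hence $\B\in\Z\A+\Z$ by Lemma~\ref{lem:orbit}.
\end{example}

Our proof of Lemma \ref{lem:one} relies on $\varphi$ having only two jumps. We do not know a criterion like {\bf (C3)} for general step functions.

Several tools above come from earlier work. The group $H(\nu)$, and the use of the times $q_n$ to produce elements of it, are from \cite{anss}; see also \cite{conze}. Towers cut along the orbit of $\B$, and the Markov chains they define, were used for Lebesgue measure by Bromberg and Ulcigrai \cite{bromberg-ulcigrai}. Square summability criteria for eigenvalues have precedents for nonsingular odometers \cite{hmp} and for linearly recurrent systems \cite{bdm}.

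\end{document}
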